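\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Mod}{\mathop{\mathrm{Mod}}\nolimits}
\newcommand{\med}{\mathop{\mathrm{med}}\nolimits}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}

\newcommand{\Proof}{\par\medskip\noindent{\it Proof: }}
\newcommand{\ProofP}[1]{\par\medskip\noindent{\it Proof #1: }}
\newcommand{\QED}{\unskip\nobreak\hfill QED\par\medskip}

\begin{document}

\title{The one percent property for mapping class groups and hierarchically
hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A probability measure on a discrete group acts by convolution on square
summable functions, and the norm of this operator is at least the mass of any
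coset of an amenable subgroup.
The group has the one percent property if, conversely, a lower bound for the
norm forces a lower bound for the mass of some such coset.
Breuillard and Jacob\'e de Naurois recently proved this for free groups.
We prove it for mapping class groups, and more generally for all
hierarchically hyperbolic groups, with a polynomial relation between the two
bounds.
In fact the set where a normalized matrix coefficient of the regular
representation exceeds $\epsilon$ is covered by $C\epsilon^{-C}$ cosets of
nilpotent subgroups.
\end{abstract}

\section{Introduction}

Kesten's theorem~\cite{Kes} describes the symmetric random walks on a group
whose spectral radius is $1$.
Much less is known about the walks whose spectral radius is only bounded away
from $0$, when no bound is placed on the size of the support or on the length
of its elements.

Let $G$ be a countable group and let $\lambda$ be its left regular
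representation on $\ell^2(G)$, given by $\lambda(x)f(y)=f(x^{-1}y)$.
For a probability measure $\mu$ on $G$ put
\[
    \lambda(\mu)=\sum_{x\in G}\mu(x)\lambda(x).
\]
If $A$ is an amenable subgroup then $\|\lambda(\mu)\|\ge\mu(xA)$ for every $x$.
Following~\cite{BJ}, $G$ has the {\em one percent property} if for every
$\epsilon>0$ there is $\delta>0$ such that every $\mu$ with
$\|\lambda(\mu)\|>\epsilon$ gives mass at least $\delta$ to a coset of an
amenable subgroup.

The problem of establishing this property goes back to Sert and to Becker and
Breuillard (see~\cite{BJ} for its history).
Breuillard and Jacob\'e de Naurois~\cite{BJ} solved it for free and fully
residually free groups, with $\delta=\exp(-8^{21}\epsilon^{-14})$, using
Ozawa's uniform exactness and the algebraic geometry of $SL_2$.
They expect the property to hold for hyperbolic groups and for finitely
generated linear groups, and they suggest that for free groups $\delta$ may be
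polynomial in $\epsilon$.
Here we solve the problem for mapping class groups.

\begin{teo}\label{teo:mcg}
Let $\Sigma$ be a connected orientable surface of finite genus with finitely
many punctures. There is a constant $C$ such that every probability measure
$\mu$ on $\Mod(\Sigma)$ gives mass at least $C^{-1}\|\lambda(\mu)\|^C$ to a
coset of an abelian subgroup.
\end{teo}

The argument applies to all the hierarchically hyperbolic groups of Behrstock,
Hagen and Sisto~\cite{BHS1,BHS2}, whose axioms are modeled on the work of Masur
and Minsky~\cite{MM}.
Besides mapping class groups, this class contains the hyperbolic groups, the
right-angled Artin groups and the cocompact lattices in products of locally
finite trees.
By a {\em nilpotent coset} we mean a left coset of a nilpotent subgroup of
class at most $2$. The main result is the following.

\begin{teo}\label{teo:cover}
Let $G$ be a hierarchically hyperbolic group. There is a constant $C$ such that
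for all unit vectors $f,f'\in\ell^2(G)$ and all $0<\epsilon\le1$ the set
\[
    \{x\in G: |\langle\lambda(x)f,f'\rangle|\ge\epsilon\}
\]
is contained in a union of at most $C\epsilon^{-C}$ nilpotent cosets.
\end{teo}

It has three consequences. In each of them $G$ is hierarchically hyperbolic and
the constants depend only on $G$.

\begin{cor}\label{cor:one}
Every probability measure $\mu$ on $G$ gives mass at least
$C^{-1}\|\lambda(\mu)\|^C$ to a nilpotent coset. In particular $G$ and all its
subgroups have the one percent property, with $\delta$ polynomial in
$\epsilon$.
\end{cor}

\begin{cor}\label{cor:product}
If $A,B\subset G$ are finite and nonempty and $|AB|\le M|B|$, then $A$ is
covered by at most $CM^C$ nilpotent cosets.
\end{cor}

\begin{cor}\label{cor:growth}
There is $\eta>0$ such that, if a finite set $S\subset G$ generates a subgroup
that is not virtually nilpotent, then
\[
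    \max_{s\in S}|sB\mathbin{\triangle}B|>\eta|B|
\]
for every finite nonempty $B\subset G$. If moreover $1\in S$, then
$|S^n|\ge(1+\eta/2)^n$ for all $n$.
\end{cor}

The expectations of~\cite{BJ} about hyperbolic groups and about the size of
$\delta$ are the case of corollary~\ref{cor:one} in which the hierarchy has a
single level.
Corollary~\ref{cor:product} is related to the lower bounds for $|A^n|$ of
Delzant and Steenbock~\cite{DS} for hyperbolic groups and of Kerr~\cite{Ker}
for mapping class groups; here $B$ is arbitrary and may be much larger than $A$.
Corollary~\ref{cor:growth} was known for mapping class groups by the work of
Mangahas~\cite{Ma}. Abbott, Ng and Spriano~\cite{ANS} proved uniform
exponential growth for $G$ itself when $G$ is virtually torsion free and not
virtually abelian.
Our exponent $C$ comes from Ramsey's theorem and is very large. We make no
claim about general linear groups or about $\mathrm{Out}(F_n)$.

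Section~\ref{sec:intervals} collects the geometry that we use.
In section~\ref{sec:aligned} we show that, after taking medians, any
sufficiently long sequence in $G$ contains a long aligned one.
In section~\ref{sec:shifts} we show that the elements which slide such a
sequence along itself have boundedly many commutators.
These two facts are combined in section~\ref{sec:coefficients}.

\section{Hierarchies and intervals}\label{sec:intervals}

From now on $G$ is a hierarchically hyperbolic group with a left invariant word
metric $d$. We recall only the part of the structure that is needed.

There is a set $\fS$ of {\em domains}, with a partial order $\sqsubseteq$
called {\em nesting} and a symmetric relation called {\em transversality}.
Each domain $W$ comes with a geodesic space $\cC W$ and a projection
$\pi_W:G\to\cC W$.
The group acts on $\fS$ preserving both relations, and this action lifts to an
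action by isometries $g:\cC W\to\cC(gW)$ with $\pi_{gW}(gx)=g\pi_W(x)$
(see~\cite[\S2.1]{DHS} for exact equivariance).
Projections are usually allowed to be uniformly bounded sets. We make them
points by choosing $e_U\in\pi_U(1)$ for each $U$ and replacing $\pi_W(x)$ by
$xe_{x^{-1}W}$, which preserves equivariance.
We write $d_W(x,y)$ for the distance between $\pi_W(x)$ and $\pi_W(y)$, so that
\[
    d_{gW}(gx,gy)=d_W(x,y).
\]
For a mapping class group the domains are essential subsurfaces, $\cC W$ is the
curve graph of $W$, and $\pi_W$ is the subsurface projection of a marking.

The next proposition is taken from~\cite{BHS2}. Items 1 and 3 and the first
assertions of items 2 and 4 are axioms, and item 5 combines the axioms of
consistency and bounded geodesic image. The second assertion of item 2 is
Lemma~2.2 of that paper and item 6 is its Lemma~2.5.

\begin{prop}\label{prop:hhg}
There are constants $E$ and $\chi$ with the following properties.
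\begin{enumerate}
\item Every $\cC W$ is $E$-hyperbolic, and $d_W\le Ed+E$.
\item A chain in $(\fS,\sqsubseteq)$ has at most $\chi$ elements. So does a set
      of domains no two of which are transverse.
\item For every $L$ there is $D(L)$ such that $d(x,y)\le D(L)$ whenever
      $d_W(x,y)\le L$ for all $W$.
\item If $U$ and $W$ are transverse, there are points $\rho^U_W\in\cC W$ and
      $\rho^W_U\in\cC U$ such that, for every $x\in G$, either $\pi_W(x)$ is
      within $E$ of $\rho^U_W$ or $\pi_U(x)$ is within $E$ of $\rho^W_U$.
\item If $W$ is properly nested in $V$, there is a point $\rho^W_V\in\cC V$
      such that, whenever $d_W(x,y)>E$, every geodesic from $\pi_V(x)$ to
      $\pi_V(y)$ passes within $E$ of $\rho^W_V$.
\item For every $L$ there is $N(L)$ such that, for all $x,y\in G$, among any
      $N(L)$ distinct domains $W$ with $d_W(x,y)>E$ there is one that is
      properly nested in a domain $V$ with $d_V(x,y)\ge L$.
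\end{enumerate}
\end{prop}

\begin{lem}\label{lem:triple}
Given three elements of $G$, there are at most $\chi$ domains in which their
three mutual distances all exceed $2E$.
\end{lem}

\Proof
If $U$ and $W$ are transverse, two of the three elements satisfy the same
alternative in item 4, so they are within $2E$ of each other in $U$ or in $W$.
Hence no two of the domains in question are transverse, and item 2 applies.
\QED

\begin{defi}
For $u,v\in G$ and $K\ge0$, the {\em interval} $[u,v]_K$ is the set of $y\in G$
such that
\[
    d_W(u,y)+d_W(y,v)\le d_W(u,v)+K\qquad\hbox{for all }W\in\fS.
\]
A finite sequence $(o_j)$ is {\em $K$-aligned} if $o_j\in[o_i,o_k]_K$ whenever
$i\le j\le k$.
\end{defi}

Both notions are equivariant under left translation. Repeated terms are
allowed, and subsequences of a $K$-aligned sequence are $K$-aligned.

We write $O(1)$ for a quantity bounded in terms of the structure of $G$ and of
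the constant $K$ in the statement at hand. It never depends on the points, on
the domain, or on the length of a sequence.

\begin{lem}\label{lem:intervals}
Let $K\ge0$ and $W\in\fS$.
\begin{enumerate}
\item[(a)] If $y,y'\in[u,v]_K$ then $[y,y']_K\subset[u,v]_{O(1)}$.
\item[(b)] If $y,y'\in[u,v]_K$ and $h=d_W(u,\cdot)$, then
\[
    d_W(y,y')=|h(y)-h(y')|+O(1),\qquad d_W(y,v)=h(v)-h(y)+O(1).
\]
\item[(c)] Let $o_0,\ldots,o_n$ be $K$-aligned and $h=d_W(o_0,\cdot)$. If
      $i\le j$ and $y\in[o_i,o_j]_K$, then
      $h(o_i)-O(1)\le h(y)\le h(o_j)+O(1)$.
\item[(d)] If $o_0,\ldots,o_n$ is $K$-aligned and $y_j\in[o_{j-1},o_j]_K$ for
      every $j$, then $y_1,\ldots,y_n$ is $O(1)$-aligned.
\end{enumerate}
\end{lem}

\Proof
By hyperbolicity, if $y\in[u,v]_K$ then $\pi_W(y)$ is within $O(1)$ of a
geodesic from $\pi_W(u)$ to $\pi_W(v)$. Conversely, a point within $R$ of this
geodesic satisfies the inequality defining the interval with constant $2R$.
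This gives (b), and it gives (a) because geodesics are uniformly quasiconvex.

In (c) the points $o_i,y,o_j$ lie in $[o_0,o_n]_{O(1)}$ by (a). By (b),
\[
    |h(o_i)-h(y)|+|h(y)-h(o_j)|\le|h(o_i)-h(o_j)|+O(1).
\]
Since $o_i\in[o_0,o_j]_K$ we also have $h(o_i)\le h(o_j)+K$, and (c) follows.
In (d), for $i<j$ we get
\[
    h(y_i)\le h(o_i)+O(1)\le h(o_{j-1})+O(1)\le h(y_j)+O(1).
\]
All the $y_j$ lie in $[o_0,o_n]_{O(1)}$, so (b) shows that they are
$O(1)$-aligned.
\QED

We also need medians. A finite median algebra of rank at most $r$ is the vertex
set of a finite CAT(0) cube complex of dimension at most $r$.
Each hyperplane, or {\em wall}, divides it into two halfspaces, and distinct
vertices are separated by some wall.
The median $\med(a,b,c)$ lies on the side of each wall that contains the
majority of $a,b,c$.
Two walls {\em cross} if the four intersections of their halfspaces are
nonempty, and at most $r$ walls can cross pairwise.
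By~\cite[Theorem 7.3]{BHS2} and the construction in its proof, $G$ is a coarse
median space of finite rank in the sense of Bowditch~\cite{Bo}, as follows.

\begin{prop}\label{prop:median}
There are an integer $r$, a function $\kappa$ and a coarsely Lipschitz map
$m:G^3\to G$ with the following properties.
\begin{enumerate}
\item $m(a,b,c)\in[a,b]_{O(1)}\cap[b,c]_{O(1)}\cap[a,c]_{O(1)}$.
\item For every $A\subset G$ with at most $t$ elements there are a finite
      median algebra $\Pi$ of rank at most $r$ and maps $\alpha:A\to\Pi$,
      $\omega:\Pi\to G$ such that, for $a\in A$ and $x,y,z\in\Pi$,
\[
    d(a,\omega\alpha(a))\le\kappa(t),\qquad
    d\big(\omega\med(x,y,z),m(\omega x,\omega y,\omega z)\big)\le\kappa(t).
\]
\end{enumerate}
\end{prop}

The first property determines every projection of $m(a,b,c)$ up to a bounded
error. By item 3 of proposition~\ref{prop:hhg} it therefore determines
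$m(a,b,c)$ up to a bounded error. So we may replace $m(a,b,c)$ by
$a\,m(1,a^{-1}b,a^{-1}c)$, and we assume from now on that
$m(ga,gb,gc)=g\,m(a,b,c)$.

\section{Aligned sequences}\label{sec:aligned}

Here we extract aligned sequences from arbitrary ones. We start in a median
algebra, where there are no error terms. The coordinates in the proof are the
usual ones on an interval of a cube complex~\cite{BCGNW}, and the final count
is Lomonosov's bound for cross-free families (see~\cite{KPT}).

\begin{lem}\label{lem:cubes}
For every $r$ there is $t$ such that the following holds for every sequence
$z_1,\ldots,z_t$ in a finite median algebra of rank at most $r$.
\begin{enumerate}
\item[(a)] There are $i<j<k<l$ with $\med(z_i,z_j,z_k)=\med(z_i,z_j,z_l)$.
\item[(b)] If there are $u,v$ with $\med(u,z_i,v)=z_i$ for all $i$, then there
      are $i<j<k$ with $\med(z_i,z_j,z_k)=z_j$.
\end{enumerate}
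\end{lem}

\Proof
Given $u$ and $v$, order by inclusion the halfspaces that contain $v$ and not
$u$. Incomparable ones have crossing walls, so by Dilworth's theorem we can fix
a partition of them into $r$ chains, some possibly empty.
Let $\phi^{uv}_c(z)$ be the number of halfspaces in the $c$-th chain that
contain $z$. Along a sequence on which $\phi^{uv}_c$ is monotone, membership in
any given halfspace of that chain changes at most once.

For (b), color each pair $i<j$ by the $r$ signs of
$\phi^{uv}_c(z_i)-\phi^{uv}_c(z_j)$, zero counting as a sign.
For large $t$ there is a monochromatic triple $i<j<k$.
A wall separating two of $z_i,z_j,z_k$ separates $u$ from $v$, so by
monotonicity it cannot separate $z_j$ from both $z_i$ and $z_k$. This
proves~(b).

For (a), color each quadruple $i<j<k<l$ by the $r$ signs of
$\phi^{z_iz_j}_c(z_k)-\phi^{z_iz_j}_c(z_l)$.
By Ramsey's theorem there is a monochromatic subsequence, which we rename
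$z_1,\ldots,z_s$, with $s$ as large as we wish in terms of $r$.
Say that a wall {\em cuts at} $i$ if it separates $z_i$ from $z_{i+1}$.
If $i$ is its first cut, the functions $\phi^{z_iz_{i+1}}_c$ are monotone along
$z_{i+2},\ldots,z_s$, so the wall cuts at most once after $i+1$.
Thus every wall has at most three cuts.

The two medians in (a) differ only if some wall separates both $z_i$ from $z_j$
and $z_k$ from $z_l$. Suppose that (a) fails. Then, for all $i\ge1$ and $k$ with
$i+2\le k\le s-1$, some wall cuts at both $i$ and $k$.
Hence the walls induce at least $\frac13\binom{s-2}{2}$ distinct partitions of
$\{1,\ldots,s\}$ into two nonempty parts.

From each of these partitions choose a part of size at most $s/2$.
Two distinct chosen parts of the same size $a$ with a common element come from
crossing walls, since neither contains the other and their union has fewer than
$s$ elements. So each index lies in at most $r$ chosen parts of size $a$, and
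there are at most $rs/a$ such parts. Summing over $a$ we obtain
\[
    \frac13\binom{s-2}{2}\le rs(1+\log s),
\]
which is false for large $s$.
\QED

The point of the next proposition is that the alignment constants do not depend
on $n$.

\begin{prop}\label{prop:ramsey}
\begin{enumerate}
\item[(a)] There is $K_0$ such that for every $n$ there is $R$ with the
      following property. Every sequence of $R$ elements of $G$ has a
      subsequence $z_1,\ldots,z_{3n}$ whose medians
      $m(z_{3j-2},z_{3j-1},z_{3j})$, $j=1,\ldots,n$, form a $K_0$-aligned
      sequence.
\item[(b)] For every $K$ there is $K'$ such that for every $n$ there is $R$
      with the following property. Every sequence of $R$ elements of an
      interval $[u,v]_K$ has a $K'$-aligned subsequence of length $n$.
\end{enumerate}
\end{prop}

\Proof
Let $t$ be given by lemma~\ref{lem:cubes}.
By proposition~\ref{prop:median} and part (a) of the lemma, there is a constant
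$H$ such that any $t$ terms of a sequence in $G$ include four, with indices
$i<j<k<l$, for which
\begin{equation}\label{eq:four}
    d\big(m(z_i,z_j,z_k),m(z_i,z_j,z_l)\big)\le H.
\end{equation}
By Ramsey's theorem a sufficiently long sequence then has a subsequence
$z_1,\ldots,z_{3n}$ in which (\ref{eq:four}) holds for all $i<j<k<l$.

Fix a domain $W$ and three of the triples $\{3j-2,3j-1,3j\}$, say
$T_1<T_2<T_3$. Consider the projections to $\cC W$ of the nine corresponding
points and of all their medians. By the tree approximation lemma for hyperbolic
spaces, this set of bounded cardinality maps to a metric tree with an additive
error $O(1)$ in distances.
Write $\bar z_i$ for the image of $\pi_W(z_i)$. The image of each median is
within $O(1)$ of the corresponding median in the tree.
In a tree, the length of $[\bar z_i,\bar z_j]\cap[\bar z_k,\bar z_l]$ is the
distance between the medians of $\bar z_i,\bar z_j,\bar z_k$ and of
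$\bar z_i,\bar z_j,\bar z_l$. By (\ref{eq:four}) this length is $O(1)$ when
$i<j<k<l$.

Let $c_1,c_2,c_3$ be the medians in the tree of the three triples.
An edge that separates $c_2$ from both $c_1$ and $c_3$ has two points
$\bar z_j,\bar z_k$ with $j<k$ in $T_2$ on one side, and points
$\bar z_i,\bar z_l$ with $i\in T_1$, $l\in T_3$ on the other.
It therefore lies in one of at most $27$ intersections of the kind just
considered. So $c_2$ is within $O(1)$ of $[c_1,c_3]$, and this proves (a).

For (b), apply proposition~\ref{prop:median} to $u$, $v$ and $t$ terms $z_i$ of
the sequence, and put $z_i'=\med(\alpha u,\alpha z_i,\alpha v)$.
Since $z_i\in[u,v]_K$, the projections of $z_i$ and of $m(u,z_i,v)$ are within
$O(1)$ in every domain. Hence $d(z_i,m(u,z_i,v))=O(1)$, and so
$d(z_i,\omega z_i')=O(1)$.
Part (b) of the lemma, applied to the $z_i'$, gives $i<j<k$ with
$d(z_j,m(z_i,z_j,z_k))=O(1)$. Thus $z_j\in[z_i,z_k]_{K'}$ for some $K'=O(1)$.
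As any $t$ terms contain such a triple, Ramsey's theorem finishes the proof.
\QED

Next we make an aligned sequence advance at every step in each of the maximal
domains where it moves appreciably.
Given $L>0$ and a sequence $P=(p_i)$, call a domain $W$ {\em relevant} if
$d_W(p_i,p_j)\ge L$ for some $i\ne j$, and {\em long} if this holds for all
$i\ne j$. Let $\cV(P)$ be the set of $\sqsubseteq$-maximal relevant domains.
Since chains are finite, every relevant domain is nested in an element of
$\cV(P)$.

\begin{lem}\label{lem:long}
Let $L>E+2K$. Then $|\cV(P)|<N(L)$ for every $K$-aligned sequence $P$.
For every $n\ge2$ there is $R$ such that every $K$-aligned sequence of length
$R$ has a subsequence $P$ of length $n$ for which all the elements of $\cV(P)$
are long.
\end{lem}

\Proof
Let $x$ and $y$ be the first and last terms of $P$. Alignment gives
$d_W(p_i,p_j)\le d_W(x,y)+2K$, so $d_W(x,y)>E$ for every relevant $W$.
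If $\cV(P)$ had $N(L)$ elements, item 6 of proposition~\ref{prop:hhg} would
contradict the maximality of one of them.

Start with a very long $K$-aligned sequence $P_0$. Given $P_k$, color each pair
of its terms by the set of $V\in\cV(P_k)$ in which their distance is at least
$L$, and let $P_{k+1}$ be a monochromatic subsequence.
There are at most $2^{N(L)}$ colors, so we can arrange that $P_\chi$ has
length $n$.
For $P_{k+1}$, each element of $\cV(P_k)$ is either long or not relevant.

Suppose that $W\in\cV(P_{k+1})$ is not long for $P_{k+1}$, and take
$V\in\cV(P_k)$ with $W\sqsubseteq V$. If $V$ were long for $P_{k+1}$ then
$V=W$ by maximality, which is impossible. So $V$ is not relevant for $P_{k+1}$.
In particular $V\ne W$, and $V$ is not long for $P_k$.
Repeating this, an element of $\cV(P_\chi)$ that is not long would produce a
chain of $\chi+1$ domains. Hence we can take $P=P_\chi$.
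\QED

\section{Shifts of an aligned sequence}\label{sec:shifts}

This section is devoted to the following proposition, which is the source of
the nilpotent subgroups.

\begin{prop}\label{prop:shifts}
For every $K$ there are $n$ and $M$ with the following property.
Let $p_1,\ldots,p_n$ be $K$-aligned and let $X\subset G$ satisfy
\[
    x^{-1}x'p_j\in[p_{j-1},p_{j+1}]_K
    \qquad\hbox{for all $x,x'\in X$ and $1<j<n$.}
\]
Then $X$ is covered by at most $M$ nilpotent cosets.
\end{prop}

For a single hyperbolic space the mechanism is familiar, see for
instance~\cite{BF}: the commutator of two translations along a long segment
almost fixes the segment, and few elements can do that.
We run it in several domains at once. Lemma~\ref{lem:few} below plays the part
of the acylindricity theorem of~\cite{BHS1}, which concerns only the top domain.

Assume that $X$ is nonempty and put $Q=X^{-1}X$, a symmetric set containing $1$.
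We fix a number $L$ that is large compared with the finitely many constants
$O(1)$ of this section, none of which depends on $L$ or on $n$.
By lemma~\ref{lem:long} we can choose $n$ so that the given sequence has a
subsequence $P$ of length $31$ for which all the elements of $\cV=\cV(P)$ are
long. Rename its terms $p_{-15},\ldots,p_{15}$.

The neighbors of $p_j$ in the original sequence lie in $[p_{j-1},p_{j+1}]_K$.
So lemma~\ref{lem:intervals}(a) gives $gp_j\in[p_{j-1},p_{j+1}]_{O(1)}$ for
$g\in Q$ and $|j|<15$. By the same lemma, for $g\in Q$ and $-15<i\le j<15$,
\begin{equation}\label{eq:shift}
    y\in[p_i,p_j]_{O(1)}\quad\Longrightarrow\quad
    gy\in[p_{i-1},p_{j+1}]_{O(1)}.
\end{equation}
The constant grows each time (\ref{eq:shift}) is used, but we use it at most
seven times in succession.

\begin{lem}\label{lem:permute}
Every $g\in Q$ permutes $\cV$.
\end{lem}

\Proof
Let $V\in\cV$. Since $V$ is long,
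$d_{gV}(gp_{-1},gp_1)=d_V(p_{-1},p_1)\ge2L-K$.
Both $gp_{-1}$ and $gp_1$ lie in $[p_{-2},p_2]_{O(1)}$, so
$d_{gV}(p_{-2},p_2)\ge2L-O(1)\ge L$.
Thus $gV\sqsubseteq V'$ for some $V'\in\cV$. In the same way
$g^{-1}V'\sqsubseteq V''$ for some $V''\in\cV$.
Then $V\sqsubseteq g^{-1}V'\sqsubseteq V''$, and the maximality of $V$ gives
$gV=V'$.
\QED

Consequently $x\cV$ is the same set for all $x\in X$. We divide $X$ into at
most $N(L)!$ parts according to the map $V\mapsto xV$ on $\cV$, and treat each
part separately. So from now on we assume that every element of $Q$ fixes every
element of $\cV$. Define
\[
    B=\{\,g\,g_1g_2g_1^{-1}g_2^{-1}g^{-1}: g,g_1,g_2\in Q\,\}.
\]

\begin{lem}\label{lem:fix}
If $c\in B$ and $V\in\cV$, then $d_V(cp_j,p_j)=O(1)$ for $|j|\le6$.
\end{lem}

\Proof
Put $h=d_V(p_{-15},\cdot)$ and $u=p_{-14}$, and for $g\in Q$ let
$\tau(g)=h(gu)-h(u)$.
Take $y\in[p_{-12},p_{12}]_{O(1)}$. By (\ref{eq:shift}) we have
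$gu\in[p_{-15},p_{-13}]_{O(1)}$ and $gy\in[p_{-13},p_{13}]_{O(1)}$.
So lemma~\ref{lem:intervals}(c) gives $h(u)\le h(y)+O(1)$ and
$h(gu)\le h(gy)+O(1)$. Since $gV=V$, part (b) of that lemma gives
\[
    h(gy)-h(gu)=d_V(gu,gy)+O(1)=d_V(u,y)+O(1)=h(y)-h(u)+O(1),
\]
that is,
\[
    h(gy)=h(y)+\tau(g)+O(1).
\]
Applying this to $g$ and $p_0$, and then to $g^{-1}$ and $gp_0$, we see that
$\tau(g^{-1})=-\tau(g)+O(1)$.

Now apply the six factors of $c$ to $p_j$ one after another. All the points
obtained lie in $[p_{-12},p_{12}]_{O(1)}$, and the values of $\tau$ cancel in
pairs up to $O(1)$. Hence $h(cp_j)=h(p_j)+O(1)$, and
lemma~\ref{lem:intervals}(b) gives the result.
\QED

\begin{lem}\label{lem:few}
The cardinality of $B$ is at most a constant $M_1$ depending only on $G$, $K$
and $L$.
\end{lem}

\Proof
Put $a=p_{-6}$, $o=p_0$ and $b=p_6$. The elements $co$, $c\in B$, are distinct,
and by (\ref{eq:shift}) they lie in $[a,b]_{O(1)}$.
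Let $t\ge\chi+3$ be larger than the cardinality of a ball of radius $D(L)$ in
$G$, and suppose that $B$ is large enough in terms of $K$, $L$ and $t$.
Proposition~\ref{prop:ramsey}(b) and lemma~\ref{lem:long} then give distinct
$c_1,\ldots,c_t\in B$ such that all the maximal relevant domains of the
sequence $y_i=c_io$ are long.
This sequence does have a relevant domain, since otherwise it would lie in a
ball of radius $D(L)$. So there is a domain $W$ with
\[
    d_W(y_i,y_j)\ge L\qquad\hbox{for all }i\ne j.
\]

By lemma~\ref{lem:intervals}(b), the numbers $h_i=d_W(a,y_i)$ differ pairwise
by at least $L-O(1)$, and $d_W(y_i,b)=d_W(a,b)-h_i+O(1)$.
As $t\ge3$, it follows that $d_W(a,b)\ge2L-O(1)\ge L$.
Hence $W$ is relevant for $P$, and $W\sqsubseteq V$ for some $V\in\cV$.
By lemma~\ref{lem:fix} we have $d_V(y_i,o)=O(1)$ for all $i$, so $W\ne V$.

We now use item 5 of proposition~\ref{prop:hhg} twice.
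First, $d_W(y_1,y_2)>E$, so $\rho^W_V$ is within $O(1)$ of $\pi_V(o)$.
Second, by lemma~\ref{lem:fix} a geodesic from $\pi_V(a)$ to $\pi_V(c_ia)$ has
length $O(1)$, while $d_V(a,o)\ge L$ because $V$ is long.
Such a geodesic does not pass within $E$ of $\rho^W_V$. The same holds for $b$,
and therefore
\[
    d_W(a,c_ia)\le E,\qquad d_W(b,c_ib)\le E.
\]
Put $W_i=c_i^{-1}W$. By equivariance,
\begin{align*}
    d_{W_i}(a,o)&=d_W(c_ia,y_i)=h_i+O(1),\\
    d_{W_i}(o,b)&=d_W(y_i,c_ib)=d_W(a,b)-h_i+O(1),\\
    d_{W_i}(a,b)&=d_W(c_ia,c_ib)=d_W(a,b)+O(1).
\end{align*}
The first line shows that the domains $W_i$ are distinct.
If we discard the two indices where $h_i$ is smallest and largest, all three
distances are at least $L-O(1)>2E$.
This gives $t-2>\chi$ domains for the triple $a,o,b$, contradicting
lemma~\ref{lem:triple}.
\QED

\ProofP{of~\ref{prop:shifts}}
Let $B_0\subset B$ be the set of commutators of two elements of $Q$, and fix
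$x_0\in X$. For $x\in X$, conjugation by $x_0^{-1}x\in Q$ defines a map
$B_0\to B$. By lemma~\ref{lem:few} there are at most $M_1^{M_1}$ such maps, and
we divide $X$ into classes accordingly.

Let $Y$ be one class. For $x,x'\in Y$ the element
$x^{-1}x'=(x_0^{-1}x)^{-1}(x_0^{-1}x')$ commutes with every element of $B_0$.
So in the group $A$ generated by $Y^{-1}Y\subset Q$ the commutators of the
generators are central, and $A$ is nilpotent of class at most $2$.
Finally $Y\subset xA$ for any $x\in Y$.
Taking into account the earlier division of $X$, we can take
$M=N(L)!\,M_1^{M_1}$.
\QED

\section{Matrix coefficients}\label{sec:coefficients}

It remains to pass from sequences to measures.
For a probability measure $\nu$ on $G$, let $\hat\nu$ be the law of
$m(z_1,z_2,z_3)$, where the $z_i$ are independent with law $\nu$.
Let $K_0$ be the constant of proposition~\ref{prop:ramsey}(a).

\begin{lem}\label{lem:random}
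For every $n$ there is $\gamma_n>0$ such that, for every $\nu$, a sequence of
$n$ independent samples of $\hat\nu$ is $K_0$-aligned with probability at least
$\gamma_n$.
Moreover, there is a $K_0$-aligned sequence $o_0,\ldots,o_n$ with
\[
    \hat\nu\big([o_{j-1},o_j]_{K_0}\big)\ge\gamma_{2n+1}
    \qquad\hbox{for }j=1,\ldots,n.
\]
\end{lem}

\Proof
Take $R$ independent samples of $\nu$, with $R$ as in
proposition~\ref{prop:ramsey}(a). At least one of their $\binom{R}{3n}$
subsequences of length $3n$ has $K_0$-aligned medians. All these subsequences
have the same law, so we can take $\gamma_n=\binom{R}{3n}^{-1}$.

For the second assertion take independent samples $u_0,\ldots,u_{2n}$ of
$\hat\nu$. There are values $o_j$ of the terms $u_{2j}$ such that, given these
values, the whole sequence is $K_0$-aligned with probability at least
$\gamma_{2n+1}$. Then $(o_j)$ is $K_0$-aligned, and each $u_{2j-1}$ lies in
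$[o_{j-1},o_j]_{K_0}$ with at least that probability.
\QED

The next lemma finds a small set that meets a bounded enlargement of every
heavy interval. Its proof is the greedy construction of weak $\epsilon$-nets of
Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK}.

\begin{lem}\label{lem:net}
There is $K_1\ge K_0$ with the following property. For every probability
measure $\sigma$ on $G$ and every $\beta>0$ there is a set $Z\subset G$, with at
most $\gamma_3^{-1}\beta^{-6}$ elements, that meets $[u,v]_{K_1}$ whenever
$\sigma([u,v]_{K_0})\ge\beta$.
\end{lem}

\Proof
Say that $z$ {\em pierces} $(y_1,\ldots,y_6)\in G^6$ if
\[
    z\in[m(y_1,y_2,y_3),m(y_4,y_5,y_6)]_{K_0}.
\]
Apply lemma~\ref{lem:random} with $n=3$ and condition on the middle sample.
This shows that, for every probability measure $\nu$, some point pierces a set
of $\nu^{\otimes6}$-measure at least $\gamma_3$.
Also, by lemma~\ref{lem:intervals}(a) and item 1 of
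proposition~\ref{prop:median}, there is $K_1\ge K_0$ such that a point piercing
six elements of $[u,v]_{K_0}$ lies in $[u,v]_{K_1}$.

Start with $Z$ empty. Suppose that $Z$ misses $[u,v]_{K_1}$ although
$I=[u,v]_{K_0}$ has $\sigma(I)\ge\beta$. Then no point of $Z$ pierces an element
of $I^6$. Let $\nu$ be $\sigma$ conditioned on $I$, and add to $Z$ a point
piercing a set of $\nu^{\otimes6}$-measure at least $\gamma_3$.
The $\sigma^{\otimes6}$-measure of the set pierced by points of $Z$ increases by
at least $\gamma_3\beta^6$. So the process stops after at most
$\gamma_3^{-1}\beta^{-6}$ steps.
\QED

We can now prove the results stated in the introduction.

\ProofP{of~\ref{teo:cover}}
We first fix the constants. Let $K_2$ be the constant given by
lemma~\ref{lem:intervals}(d) for $K_1$, and let $K_3\ge K_2$ be the constant
given by lemma~\ref{lem:intervals}(a) for $K_2$.
Let $n$ and $M$ be given by proposition~\ref{prop:shifts} for $K_3$.
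These numbers depend only on $G$. Put
\[
    \theta=\epsilon^2/2,\qquad \beta=\gamma_{4n+3}\,\theta^3.
\]
The functions $F=|f|^2$ and $F'=|f'|^2$ are probability measures on $G$.
Let $Z$ and $Z'$ be the sets given by lemma~\ref{lem:net}, with this $\beta$,
for $\widehat F$ and $\widehat{F'}$ respectively.

For $a=(a_1,\ldots,a_n)\in Z^n$ and $b=(b_0,\ldots,b_n)\in(Z')^{n+1}$, let
$X(a,b)$ be the set of $x\in G$ for which the sequence
\[
    b_0,\ xa_1,\ b_1,\ xa_2,\ \ldots,\ xa_n,\ b_n
\]
is $K_2$-aligned. Suppose that this set is nonempty. Then $a$ is $K_2$-aligned.
For $x,x'\in X(a,b)$ and $1<j<n$ we have
\[
    x'a_j\in[b_{j-1},b_j]_{K_2},\qquad
    b_{j-1},b_j\in[xa_{j-1},xa_{j+1}]_{K_2},
\]
and so $x^{-1}x'a_j\in[a_{j-1},a_{j+1}]_{K_3}$.
By proposition~\ref{prop:shifts}, $X(a,b)$ is covered by $M$ nilpotent cosets.

We claim that every $x$ with $|\langle\lambda(x)f,f'\rangle|\ge\epsilon$
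belongs to some $X(a,b)$. Put $w(y)=\min\{F(y),F'(xy)\}$. By the
Cauchy--Schwarz inequality,
\[
    \epsilon\le\sum_y\sqrt{F(y)F'(xy)}
    \le\Big(\sum_y w(y)\Big)^{1/2}\Big(\sum_y\big(F(y)+F'(xy)\big)\Big)^{1/2},
\]
so $w$ has total mass at least $\theta$. Let $\nu$ be $w$ divided by its total
mass. Then $F(y)\ge\theta\nu(y)$ and $F'(xy)\ge\theta\nu(y)$ for all $y$.
Since $m$ is equivariant, for every $I\subset G$ we get
\[
    \widehat F(I)\ge\theta^3\hat\nu(I),\qquad
    \widehat{F'}(xI)\ge\theta^3\hat\nu(I).
\]
By lemma~\ref{lem:random} there is a $K_0$-aligned sequence
$o_0,\ldots,o_{2n+1}$ such that each interval $I_j=[o_{j-1},o_j]_{K_0}$ has
$\hat\nu(I_j)\ge\gamma_{4n+3}$. Then $\widehat F(I_j)\ge\beta$ and
$\widehat{F'}(xI_j)\ge\beta$. So we can choose
\begin{align*}
    a_j&\in Z\cap[o_{2j-1},o_{2j}]_{K_1}&&(1\le j\le n),\\
    b_j&\in Z'\cap[xo_{2j},xo_{2j+1}]_{K_1}&&(0\le j\le n).
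\end{align*}
Lemma~\ref{lem:intervals}(d), applied to the sequence $(xo_j)$, shows that
$x\in X(a,b)$, as claimed.

Hence the set in the theorem is covered by at most
\[
    M\,|Z|^n|Z'|^{n+1}\le M\big(\gamma_3^{-1}\beta^{-6}\big)^{2n+1}
\]
nilpotent cosets. The right hand side is a constant times
$\epsilon^{-36(2n+1)}$.
\QED

\ProofP{of~\ref{cor:one}}
This averaging step is as in~\cite{BJ}. Put $\epsilon=\|\lambda(\mu)\|/3$ and
choose unit vectors with $|\langle\lambda(\mu)f,f'\rangle|\ge2\epsilon$.
If $\Omega$ is the set in theorem~\ref{teo:cover}, then
\[
    2\epsilon\le\sum_x\mu(x)\,|\langle\lambda(x)f,f'\rangle|
    \le\epsilon+\mu(\Omega).
\]
So $\mu(\Omega)\ge\epsilon$, and one of the cosets covering $\Omega$ has mass at
least $\epsilon^{C+1}/C$. This is the stated bound, with a larger $C$.
For a measure on a subgroup $\Gamma$, the norms on $\ell^2(\Gamma)$ and on
$\ell^2(G)$ agree, and a nonempty intersection of a nilpotent coset with
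$\Gamma$ is a nilpotent coset of $\Gamma$.
\QED

\ProofP{of~\ref{teo:mcg}}
The group $\Mod(\Sigma)$ is hierarchically hyperbolic~\cite{BHS2}.
Birman, Lubotzky and McCarthy~\cite[Theorem B]{BLM} proved that every solvable
subgroup of $\Mod(\Sigma)$ has an abelian subgroup whose index is bounded in
terms of $\Sigma$. So a nilpotent coset is a union of boundedly many cosets of
an abelian subgroup, and corollary~\ref{cor:one} gives the result.
\QED

\ProofP{of~\ref{cor:product}}
Let $f$ and $f'$ be the indicator functions of $B$ and $AB$, normalized to be
unit vectors. For $x\in A$ we have
$\langle\lambda(x)f,f'\rangle=(|B|/|AB|)^{1/2}\ge M^{-1/2}$.
Now apply theorem~\ref{teo:cover}.
\QED

\ProofP{of~\ref{cor:growth}}
Suppose that there is no such $\eta$. Then for every $k$ there are a finite set
$S_k$, generating a group $\Gamma_k$ that is not virtually nilpotent, and a
finite nonempty set $B_k$ with $|sB_k\mathbin{\triangle}B_k|\le|B_k|/k$ for all
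$s\in S_k$. Put $T_k=S_k\cup S_k^{-1}\cup\{1\}$.
Every $x\in T_k^k$ satisfies $|xB_k\cap B_k|\ge|B_k|/2$.
By theorem~\ref{teo:cover}, $T_k^k$ is covered by nilpotent cosets
$x_{k,i}A_{k,i}$, $i=1,\ldots,q$, with $q$ independent of $k$.

In a nonprincipal ultrapower of $G$, let $T$ and $A_i$ be the ultraproducts of
the $T_k$ and of the $A_{k,i}$. The group $\Lambda=\bigcup_jT^j$ is covered by
finitely many cosets of the subgroups $\Lambda\cap A_i$.
By Neumann's lemma~\cite{Ne}, in any covering of a group by finitely many cosets
one of the subgroups has finite index.
Hence $T^{j+1}\subset T^jA_i$ for some $i$ and $j$, and so
$T_k^{j+1}\subset T_k^jA_{k,i}$ for some $k$.
By induction on word length, $\Gamma_k\subset T_k^jA_{k,i}$.
Since $T_k^j$ is finite, the nilpotent group $\Gamma_k\cap A_{k,i}$ has finite
index in $\Gamma_k$, a contradiction.

For the last assertion take $B=S^n$. For a suitable $s\in S$,
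\[
    |S^{n+1}|\ge|sB\cup B|=|B|+\tfrac12|sB\mathbin{\triangle}B|
    \ge(1+\eta/2)|S^n|,
\]
and the bound follows by induction on $n$.
\QED

\end{document}
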